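\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\uv}{\mathbf{u}}

\title{A Higman embedding theorem for linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a finitely generated group of matrices over a field $k$.
By a theorem of Higman \cite[1961]{Hig}, $\Gamma$ is a subgroup of a finitely
presented group. Thomson \cite[1977]{Tho} showed that the larger group can be taken
linear if $\Gamma$ is solvable. We prove that it can always be taken linear, over
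the same field $k$. In characteristic $0$ we bound its degree effectively in terms
of a presentation of the ring of matrix entries. We also show that finite
presentability cannot be strengthened to type $FP_\infty$, and that a version
which keeps the degree would imply open finiteness statements for $K_2$.
The proof realizes a finitely generated domain as a ring of matrices over a
polynomial ring, and then applies known results on Steinberg groups.
\end{abstract}

\section{Introduction}\label{1}

A group is called \emph{linear} over a field $k$ if it is isomorphic to a subgroup of
$\GL_n(k)$ for some $n$. We refer to $n$ as the \emph{degree}.
A finitely generated linear group need not be finitely presented. A standard
example is the wreath product
\begin{equation}\label{1.1}
\Zz\wr\Zz\cong\left\langle
\begin{pmatrix}1&1\\0&1\end{pmatrix},\
\begin{pmatrix}t&0\\0&1\end{pmatrix}\right\rangle\subset\GL_2(\Qq(t)).
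\end{equation}
This paper concerns the question whether every finitely generated linear group
can be embedded in a finitely presented linear group.

Higman \cite[1961]{Hig} proved that every finitely generated, recursively presented
group embeds in a finitely presented group. This applies to finitely generated linear
groups, but the construction gives no linear representation of the larger group.
Whether Higman's theorem holds inside a given class of groups depends on the class.
Baumslag \cite[1973]{Bau} and Remeslennikov \cite[1973]{Rem} proved it for metabelian
groups, and Thomson \cite[1977]{Tho} proved it for solvable linear groups.
Rauzy \cite[2021]{Rau} showed that it fails for residually finite groups, even for
those with solvable word problem.

For groups of matrices over a global field, a positive answer follows from the finite
presentability of $S$-arithmetic groups of large rank; see Borel and Serre
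\cite[1976]{BS} and Rehmann and Soul\'e \cite[1976]{RS}. In general, a finitely
generated linear group lies in $\GL_n(A)$ for a finitely generated domain $A$.
The Steinberg group $\St_n(A)$ is finitely presented for $n\ge4$, by \cite{RS} and
Krsti\'c and McCool \cite[1999]{KM}. But to pass from $\St_n(A)$ to a group of matrices
one needs $K_2(A)$ to be finitely generated. For regular $A$ this is a case of a
conjecture of Bass, which is open already for rings of functions on arithmetic surfaces.

We answer the question for all linear groups, without using this conjecture.
To our knowledge the general case has not been settled before. The proof is short,
and its deep ingredients are the known theorems collected in Section \ref{2}.

We fix the following notation. Let $A$ be a commutative domain which is finitely
generated as a ring. Let $K$ be its quotient field, and $q\ge0$ the transcendence degree
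of $K$ over its prime field. By a \emph{base ring} we mean a prime field $\Ff_p$, or a ring
$\Zz[1/M]$ with $M$ a positive integer.

\begin{theorem}\label{th:1.1}
Let $n\ge1$. There are a base ring $\Lambda$ with the same characteristic as $A$,
an integer $N\ge q+4$, and an injective homomorphism
\begin{equation}\label{1.2}
\GL_n(A)\hookrightarrow\SL_N(\Lambda[X_1,\ldots,X_q]).
\end{equation}
The group on the right is finitely presented and has Kazhdan's property $(T)$.
\end{theorem}

\begin{corollary}\label{co:1.2}
Let $k$ be any field. Every finitely generated group which is linear over $k$ embeds
in a finitely presented group which is linear over $k$.
\end{corollary}

\begin{proof}
Let $\Gamma\subset\GL_n(k)$ be generated by $\gamma_1,\ldots,\gamma_s$. Apply
Theorem \ref{th:1.1} to the subring $A$ of $k$ generated by the entries of the
matrices $\gamma_i^{\pm1}$. The field $k$ contains $\Lambda$, and it contains $q$
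elements algebraically independent over the prime field. Hence
$\Lambda[X_1,\ldots,X_q]$ is isomorphic to a subring of $k$.
\end{proof}

There is a similar statement for matrices over rings with zero divisors.

\begin{corollary}\label{co:1.3}
Let $R$ be a commutative ring. Every finitely generated subgroup of $\GL_n(R)$ embeds
in a finitely presented subgroup of $\GL_N(R')$, for some $N$ and some finite
product of fields $R'$.
\end{corollary}

\begin{proof}
We may take $R$ finitely generated, hence Noetherian. By Wehrfritz \cite[1976]{Weh},
the automorphism group of a Noetherian module over a commutative ring embeds in a finite
direct product of linear groups over fields. Apply Corollary \ref{co:1.2} to the
projection of the given subgroup to each factor, and take the direct product of the
resulting finitely presented groups.
\end{proof}

Next, we make Theorem \ref{th:1.1} quantitative in characteristic $0$. Write
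\begin{equation}\label{1.3}
A\cong\Zz[T_1,\ldots,T_r]/(f_1,\ldots,f_m),\qquad r\ge1.
\end{equation}
For a non-zero polynomial $g$ over $\Zz$, let $\deg g$ be its total degree, and $h(g)$
the logarithm of the largest absolute value of a coefficient.

\begin{theorem}\label{th:1.4}
Suppose that $A$ has characteristic $0$ and is given by \eqref{1.3}, with
$\deg f_i\le d$ and $h(f_i)\le h$ for all $i$, where $d,h\ge1$. Then in Theorem
\ref{th:1.1} one can take $\Lambda=\Zz[1/M]$ with
\[
N\le n(2d)^{c^r},\qquad \log M\le(2d)^{c^r}(h+1).
\]
Here $c>1$ is absolute and effectively computable.
\end{theorem}

Corollary \ref{co:1.2} raises the degree, and it gives finite presentability only.
For abstract groups more is true: a recent preprint \cite[2026]{OAI} embeds every
finitely presented group in a group of type $F_\infty$. Our last theorem describes what
stands in the way of improving the corollary in these two directions.
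We write $E_n(A)$ for the subgroup of $\GL_n(A)$ generated by the elementary matrices.
It is finitely generated for $n\ge3$.

\begin{theorem}\label{th:1.5}
Let $n\ge q+4$.

(i) Let $L\supseteq K$ be a field. If $E_n(A)$ is contained in a finitely presented
subgroup of $\GL_n(L)$, then the image of $K_2(A)$ in $K_2(L)$ is finitely generated.

(ii) Suppose that every finite subset of $K$ lies in a finitely generated subring $A'$
of $K$ with $K_2(A')$ finitely generated. Then every finitely generated subgroup of
$\GL_n(K)$ is contained in a finitely presented subgroup of $\GL_n(K)$.

(iii) The group \eqref{1.1} does not embed in any linear group of type $FP_\infty$.
\end{theorem}

The proof of Theorem \ref{th:1.1} runs as follows. We enlarge $A$ to a domain $B$ which
is free of finite rank over a polynomial ring with one element $f$ inverted. Domains of
this shape were used for Diophantine equations by Gy\H{o}ry \cite[1983]{Gy} and by
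Evertse and Gy\H{o}ry \cite[2013]{EG}; the estimates for $B$ needed in Theorem
\ref{th:1.4} are taken from \cite{EG}. We then treat $1/f$ as a new variable and change
coordinates as in the normalization lemma of Noether and Nagata. This makes $B$ free of
finite rank over a polynomial ring with no non-constant element inverted. Restriction of
scalars now gives \eqref{1.2}. In this way the unknown group $K_2(A)$ is replaced by
$K_2(\Lambda)$, which is finite.

\section{Finite presentations over polynomial rings}\label{2}

For a commutative ring $R$ and $N\ge3$, the Steinberg group $\St_N(R)$ has generators
$x_{ij}(a)$, where $a\in R$ and $1\le i\ne j\le N$, and relations
\begin{align*}
x_{ij}(a)x_{ij}(b)&=x_{ij}(a+b),\\
[x_{ij}(a),x_{jl}(b)]&=x_{il}(ab)\quad(i\ne l),\\
[x_{ij}(a),x_{kl}(b)]&=1\quad(j\ne k,\ i\ne l).
\end{align*}
It is perfect and maps onto $E_N(R)$. The kernel of this map is denoted by $K_2(N,R)$.
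The direct limit of these kernels is $K_2(R)$. It is central in the stable Steinberg group,
and is naturally isomorphic to $H_2(E(R),\Zz)$, where $E(R)=\bigcup_NE_N(R)$;
see Milnor \cite[\S5]{Mil}.

\begin{proposition}\label{pr:2.1}
Let $R$ be a finitely generated commutative ring.

(i) If $N\ge4$, then $\St_N(R)$ is finitely presented.

(ii) If $N\ge\dim R+3$, then $K_2(N,R)\to K_2(R)$ is an isomorphism.

(iii) If $R$ is regular, then $K_2(R)\to K_2(R[X_1,\ldots,X_q])$ is an isomorphism.

(iv) If $R$ is a base ring and $N\ge3$, then
$\SL_N(R[X_1,\ldots,X_q])=E_N(R[X_1,\ldots,X_q])$.

(v) If $N\ge3$, then $E_N(R)$ has property $(T)$.
\end{proposition}

\begin{proof}
For (i) see \cite{RS} and \cite{KM}. The result in \cite{KM} is stated for finitely
presented rings, and $R$ is one by Hilbert's basis theorem. Part (ii) is the
stability theorem of van der Kallen \cite[1976]{vdK}. Part (iii) is due to Quillen
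\cite[1973]{Qui}, and (iv) to Suslin \cite[1977]{Sus}. Part (v) is due to Shalom and
Vaserstein; it is contained in Ershov and Jaikin-Zapirain \cite[Theorem 1.1]{EJ}.
\end{proof}

\begin{lemma}\label{le:2.2}
Let $R$ be a finitely generated commutative ring with $K_2(R)$ finitely generated.
Then $E_N(R)$ is finitely presented for $N\ge\max(4,\dim R+3)$.
\end{lemma}

\begin{proof}
By Proposition \ref{pr:2.1} (i), (ii), the group $E_N(R)$ is the quotient of a finitely
presented group by a finitely generated normal subgroup.
\end{proof}

\begin{corollary}\label{co:2.3}
Let $\Lambda$ be a base ring, $P:=\Lambda[X_1,\ldots,X_q]$ and $N\ge q+4$. Then
$\SL_N(P)$ is finitely presented and has property $(T)$.
\end{corollary}

\begin{proof}
We have $K_2(\Ff_p)=0$ and $K_2(\Zz)\cong\Zz/2\Zz$ by \cite[\S\S9, 10]{Mil}.
Quillen's localization sequence \cite{Qui} contains the exact sequence
\[
K_2(\Zz)\longrightarrow K_2(\Zz[1/M])\longrightarrow\bigoplus_{p\mid M}\Ff_p^*.
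\]
Thus $K_2(\Lambda)$ is finite, and so is $K_2(P)$ by Proposition \ref{pr:2.1} (iii).
Since $\dim P\le q+1$, Lemma \ref{le:2.2} shows that $E_N(P)$ is finitely presented.
Parts (iv) and (v) of Proposition \ref{pr:2.1} finish the proof.
\end{proof}

\section{A reduction}\label{3}

Let $z_1,\ldots,z_r$ generate $A$ as a ring. We number them so that $z_1,\ldots,z_q$
is a transcendence basis of $K$ over the prime field. Let $A_0$ be the subring generated
by $z_1,\ldots,z_q$. It is a polynomial ring over $\Zz$ or over $\Ff_p$. Let $K_0$ be its
quotient field, and put $D:=[K:K_0]$.

\begin{lemma}\label{le:3.1}
There are a non-zero $f\in A_0$ and a subring $B$ of $K$, containing $A$ and $f^{-1}$,
such that $B$ is a free $A_0[f^{-1}]$-module of rank $D$.
\end{lemma}

\begin{proof}
Choose a basis $\omega_1=1,\omega_2,\ldots,\omega_D$ of $K$ over $K_0$. Express all
products $\omega_i\omega_j$ and all generators $z_l$ in this basis. Let $f\in A_0$ be a
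common denominator of the finitely many coordinates which occur. Then
\[
B:=A_0[f^{-1}]\,\omega_1\oplus\cdots\oplus A_0[f^{-1}]\,\omega_D
\]
is closed under multiplication, and it contains $1,z_1,\ldots,z_r$ and $f^{-1}$.
\end{proof}

For Theorem \ref{th:1.4} we need bounds for $D$ and $f$. From now on, the constants
implied by $O(\cdot)$ are absolute and effectively computable.

\begin{lemma}\label{le:3.2}
Under the hypotheses of Theorem \ref{th:1.4}, let $z_1,\ldots,z_r$ be the images of
$T_1,\ldots,T_r$, suitably ordered. Then $D\le d^r$, and in Lemma \ref{le:3.1} one can
choose $f$ with
\begin{equation}\label{3.1}
\deg f\le(2d)^{\exp O(r)},\qquad h(f)\le(2d)^{\exp O(r)}(h+1).
\end{equation}
\end{lemma}

\begin{proof}
If $q=r$, take $f=1$ and $B=A$. Let $q<r$. Evertse and Gy\H{o}ry
\cite[Lemma 3.2, Corollary 3.4, Lemma 3.6]{EG} prove that $D\le d^{r-q}$, and that there
are $y\in A$ and a non-zero $f\in A_0$ with the following properties:
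$K=K_0(y)$; the monic minimal polynomial of $y$ over $K_0$ has coefficients in $A_0$;
the bounds \eqref{3.1} hold; and $A\subseteq A_0[y,f^{-1}]$.
The ring $B:=A_0[y,f^{-1}]$ has the basis $1,y,\ldots,y^{D-1}$ over $A_0[f^{-1}]$.
\end{proof}

\section{Removing the denominator}\label{4}

We keep the notation of Section \ref{3}, and put $\delta:=\deg f$. In characteristic $0$,
our change of coordinates comes from a specialization of the homogeneous part
$f_\delta$ of $f$ of degree $\delta$.

\begin{lemma}\label{le:4.1}
Suppose that $A$ has characteristic $0$. There is $\uv\in\{0,1,\ldots,\delta\}^q$ such
that $M:=|f_\delta(\uv)|$ is non-zero. Moreover,
\begin{equation}\label{4.1}
\log M\le h(f)+(q+\delta)\log(\delta+1).
\end{equation}
\end{lemma}

\begin{proof}
A non-zero polynomial of degree at most $\delta$ in each variable cannot vanish on all of
$\{0,\ldots,\delta\}^q$, as one sees by induction on $q$. The polynomial $f_\delta$ has at
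most $(\delta+1)^q$ terms. At $\uv$, each has absolute value at most
$\exp(h(f))(\delta+1)^\delta$.
\end{proof}

Put $\Lambda:=\Zz[1/M]$ in characteristic $0$, and $\Lambda:=\Ff_p$ in characteristic $p$.

\begin{proposition}\label{pr:4.2}
The ring $C:=\Lambda[z_1,\ldots,z_q,f^{-1}]$ has a subring
$P\cong\Lambda[X_1,\ldots,X_q]$ over which it is a free module of finite rank $e$.
In characteristic $0$ one can take $e=\delta+1$.
\end{proposition}

\begin{proof}
With a new variable $W$ we have
\[
C\cong\Lambda[z_1,\ldots,z_q,W]/(Wf-1).
\]
For any $\varphi_1,\ldots,\varphi_q\in\Lambda[W]$, the elements
$X_i:=z_i-\varphi_i(W)$ and $W$ form another system of variables for the polynomial
ring on the right. Hence $C\cong P[W]/(G)$, where $P:=\Lambda[X_1,\ldots,X_q]$ and
\[
G:=W\cdot f\big(X_1+\varphi_1(W),\ldots,X_q+\varphi_q(W)\big)-1.
\]
Suppose that $G$, as a polynomial in $W$, has degree $e\ge1$ and leading coefficient
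in $\Lambda^*$. Then division with remainder shows that $1,W,\ldots,W^{e-1}$ is a basis
of $C$ over $P$. In particular, $P\to C$ is injective. So it suffices to choose the
$\varphi_i$ such that $G$ has this form.

In characteristic $0$, take $\varphi_i:=u_iW$ with $\uv$ from Lemma \ref{le:4.1}.
Then $G$ has degree $\delta+1$ in $W$. Its leading coefficient is
$f_\delta(\uv)=\pm M$, a unit of $\Lambda$.

In characteristic $p$, take $\varphi_i:=W^{(\delta+1)^{i-1}}$. A monomial
$z_1^{a_1}\cdots z_q^{a_q}$ occurring in $f$ becomes a monic polynomial in $W$ over $P$,
of degree $\sum_ia_i(\delta+1)^{i-1}$. Since $0\le a_i\le\delta$, distinct monomials give
distinct degrees. The leading coefficient of $G$ is therefore one of the non-zero
coefficients of $f$, and it lies in $\Ff_p^*$.
\end{proof}

\section{Proofs of Theorems \ref{th:1.1} and \ref{th:1.4}}\label{5}

\begin{proof}[Proof of Theorem \ref{th:1.1}]
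Take $f,B$ from Lemma \ref{le:3.1}, and $\Lambda,C,P,e$ from Section \ref{4}.
Let $B'$ be the subring of $K$ generated by $B$ and $\Lambda$. Thus $B'=B[1/M]$ in
characteristic $0$, and $B'=B$ otherwise. The ring $B'$ contains $A$, and it is free of
rank $D$ over $C$. By Proposition \ref{pr:4.2} it is free of rank $De$ over $P$.

The group $\GL_n(A)$ acts faithfully on $(B')^n\cong P^{nDe}$ by $P$-linear automorphisms.
A choice of basis gives an injective homomorphism
\[
\rho:\GL_n(A)\longrightarrow\GL_{nDe}(P).
\]
Put
\begin{equation}\label{5.1}
N:=\max(nDe+1,\,q+4).
\end{equation}
Then
\[
g\longmapsto\diag\big(\rho(g),\,(\det\rho(g))^{-1},\,1,\ldots,1\big)
\]
is an injective homomorphism from $\GL_n(A)$ to $\SL_N(P)$. By Corollary \ref{co:2.3},
the latter group is finitely presented and has property $(T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:1.4}]
In the preceding proof, choose $f$ as in Lemma \ref{le:3.2}. Then $q\le r$, $D\le d^r$ and
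$e=\delta+1\le(2d)^{\exp O(r)}$. So \eqref{5.1} gives $N\le n(2d)^{\exp O(r)}$.
Substituting \eqref{3.1} into \eqref{4.1} gives $\log M\le(2d)^{\exp O(r)}(h+1)$.
\end{proof}

\section{Proof of Theorem \ref{th:1.5}}\label{6}

All homology groups have coefficients in $\Zz$. Every finitely generated subring of $K$
has Krull dimension at most $q+1$. Hence Proposition \ref{pr:2.1} (i), (ii) apply to it
in degree $n\ge q+4$.

\begin{proof}[Proof of (i)]
Let $E_n(A)\subseteq H\subseteq\GL_n(L)$ with $H$ finitely presented.
By Proposition \ref{pr:2.1} (ii), the group $\St_n(A)$ is a central extension of $E_n(A)$
by $K_2(A)$. Since $\St_n(A)$ is perfect, the associated map
$H_2(E_n(A))\to K_2(A)$ is surjective. By naturality, the image of $K_2(A)$ in
$K_2(L)=H_2(\SL(L))$ equals the image of $H_2(E_n(A))$. Call this image $J$.

The map $H_2(\SL(L))\to H_2(\GL(L))$ of stable groups is injective. Indeed,
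$g\mapsto\diag((\det g)^{-1},g)$ defines a homomorphism $\GL(L)\to\SL(L)$.
Its restriction to each $\SL_l(L)$ is conjugate in $\SL(L)$ to the inclusion, so it
induces a left inverse on homology.

Consequently $J$ is isomorphic to the image of $H_2(E_n(A))$ in $H_2(\GL(L))$.
This lies in the image of $H_2(H)$, which is a finitely generated abelian group because
$H$ is finitely presented. Hence $J$ is finitely generated.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $\gamma_1,\ldots,\gamma_s\in\GL_n(K)$. By Gaussian elimination, $\gamma_i$ is a product
of elementary matrices and the matrix $\tau_i:=\diag(\det\gamma_i,1,\ldots,1)$.
Choose a finitely generated subring $A'$ of $K$, with $K_2(A')$ finitely generated, which
contains the entries of these elementary matrices and the elements
$(\det\gamma_i)^{\pm1}$.

The $\tau_i$ commute with each other and normalize $E_n(A')$. The group
\[
H:=\langle E_n(A'),\tau_1,\ldots,\tau_s\rangle
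\]
contains all $\gamma_i$, and $H/E_n(A')$ is a finitely generated abelian group.
By Lemma \ref{le:2.2}, the group $E_n(A')$ is finitely presented. Hence so is $H$.
\end{proof}

\begin{proof}[Proof of (iii)]
Suppose that $\Zz\wr\Zz\subseteq H\subseteq\GL_N(k)$, with $H$ of type $FP_\infty$.
In particular, $H$ is finitely generated. By the Lie--Kolchin--Mal'cev theorem, a subgroup
of finite index in $\Zz\wr\Zz$ is triangularizable over $\overline k$. Its commutator
subgroup is non-trivial, torsion-free and unipotent. This forces $k$ to have
characteristic $0$.

By Selberg's lemma, $H$ has a torsion-free subgroup $H'$ of finite index, and $H'$ is
again of type $FP_\infty$. Kropholler \cite[1993]{Kro} proved that a torsion-free linear
group of type $FP_\infty$ has finite cohomological dimension. But $H'\cap(\Zz\wr\Zz)$
contains free abelian groups of every finite rank, which is a contradiction.
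\end{proof}

\end{document}
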